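\documentclass[a4paper]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{stmaryrd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\cur}[1]{\llbracket#1\rrbracket}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
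\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title[The Lagrangian Plateau problem]{The Lagrangian Plateau problem without exactness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for $n\ge 3$ every isotropic integral $(n-1)$-cycle in $\R^{2n}$ bounds a Lagrangian current of least mass. Nothing is assumed about the periods of the Liouville form. The least mass is at most a dimensional constant times the diameter times the mass of the cycle, and this order is optimal.\\
The same inequality gives a compactness theorem in every symplectic manifold: weak limits of mass minimizing Lagrangian currents with locally bounded mass are minimizing, and no mass is lost in the limit.
\end{abstract}

\maketitle

\section*{Introduction}
The minimization of volume among Lagrangian cycles was proposed by R.~Schoen and J.~Wolfson, \cite{SW1}, \cite{SW2}, as a way to construct special Lagrangian submanifolds. The basic difficulty is the lack of competitors. The cone over an isotropic cycle is in general not isotropic, and neither is the result of a Federer--Fleming deformation.\\
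For surfaces there is a substitute due to M.~Gromov \cite{Gromov} and D.~Allcock \cite{Allcock}: a loop on which the Liouville form has integral zero bounds an isotropic disc of quadratic area. It is used in \cite{SW2} to prove H\"older continuity and strong compactness of minimizing Lagrangian maps. Non-orientable fillings of loops are studied in \cite{Qiu}, \cite{Goldstein}.\\
In higher dimensions the known filling inequalities concern \emph{exact} cycles, i.e.\ projections of horizontal cycles in the Heisenberg group. They are due to Gromov \cite{Gromov} and R.~Young \cite{Young}, and for integral currents to G.~Basso, S.~Wenger and R.~Young \cite{BWY}. With their help G.~Orriols \cite{Orriols} solved the Legendrian Plateau problem and proved that its solutions are regular on a dense open set.

Exactness is a strong restriction. It fails for every product of round circles. It also excludes the thin cylinders $S^1_\varepsilon\times\R$, which are Lagrangian minimizers by a result of W.~Minicozzi \cite{Minicozzi}. The introduction of \cite{Orriols} identifies such thin regions as the obstacle to a theory of general Lagrangian currents.

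In this note we settle existence and compactness for that theory. Let $\lambda=\sum_{i=1}^n x_i\,dy_i$ and $\omega=d\lambda$ on $\R^{2n}$. A current $T$ is \emph{isotropic} if $T\res\omega=0$, and \emph{Lagrangian} if in addition its dimension is $n$. Integral currents have compact support. We call an integral $k$-cycle $S$, $k\ge1$, \emph{admissible} if it is isotropic and, in case $k=1$, satisfies $S(\lambda)=0$.

\begin{theorem}[Plateau problem]\label{theo:plateau}
Let $1\le k\le n-1$. An integral $k$-cycle $S$ in $\R^{2n}$ bounds an isotropic integer rectifiable current of finite mass if and only if it is admissible. In that case there is such a current of least mass, and the infimum over compactly supported competitors is the same.\\
In particular, for $n\ge3$ every isotropic integral $(n-1)$-cycle bounds a Lagrangian current of least mass.
\end{theorem}

The statement is false for classical competitors. There are flat isotropic $2$-tori in $\R^6$ that bound no oriented Lagrangian manifold, and not even a finite chain of Lagrangian Lipschitz simplices (example \ref{ex:torus}). Our competitors are infinite sums. They come with the following estimate, which is the main result.

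\begin{theorem}[cone inequality]\label{theo:cone}
There is $C=C(n)$ such that, for $1\le k\le n-1$, every admissible $k$-cycle $S$ supported in a ball $B_r(p)\subset\R^{2n}$ is the boundary of an isotropic integral current $R$ with
\[
\spt R\subset B_{Cr}(p)\qquad\text{and}\qquad \M(R)\le C\,r\,\M(S).
\]
\end{theorem}

For exact cycles one also has the isoperimetric bound $\M(R)\le C\,\M(S)^{(k+1)/k}$, \cite{BWY}. Without exactness that bound fails for every $k$, and the linear dependence on $\M(S)$ in theorem \ref{theo:cone} is optimal (example \ref{ex:tube}). The linear bound is nevertheless enough to glue competitors.

\begin{theorem}[compactness]\label{theo:compact}
Let $U$ be an open subset of a symplectic $2n$-manifold with an arbitrary Riemannian metric, and let $2\le k\le n$. Let $T_i$ be isotropic minimizing $k$-cycles in $U$ (definition \ref{def:min}) with locally uniformly bounded mass. Then a subsequence converges weakly to an isotropic minimizing cycle $T$, and $\norm{T_i}\to\norm{T}$ as Radon measures along this subsequence.
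\end{theorem}

For $k=n$ this applies to the mass minimizers in Lagrangian homology classes and to their blow-ups with bounded mass ratios. We do not prove regularity of the minimizers. Nor do we know whether those of theorem \ref{theo:plateau} have compact support.

The proof of theorem \ref{theo:cone} does not deform the cycle. We cut it along a grid and subtract boundaries until it falls apart into small isotropic cycles, and then we iterate. The obstruction to falling apart is a $(k-1)$-cycle with coefficients in $\R/\Z$, which we call the flux. A loop of symplectic area $t$ needs length of order $\sqrt t$, so the flux is measured in a concave norm. Its large scale part is removed with thin tubes.\\
Several ingredients are known. The periodic horizontal complex of section \ref{sec:complex}, and its use together with dilations, go back to \cite{Gromov} and \cite{Young}; we obtain it from the extension theorem of Wenger and Young \cite{WY}. Correcting the integral of $\lambda$ on one-dimensional pieces appears in \cite[Proposition 2.1]{SW2}. The bookkeeping is A.~Weil's double complex \cite{Weil}. Deriving compactness from a cell by cell gluing is the method of S.~Luckhaus \cite{Luckhaus}, and the gluing lemma \ref{lem:glue} is an isotropic counterpart of Wenger's theorem on weak and flat convergence \cite{Wenger}.

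Section \ref{sec:def} fixes the notation. Section \ref{sec:flux} introduces decompositions and their flux, and section \ref{sec:complex} provides the model currents and the tubes. Theorem \ref{theo:cone} is proved in section \ref{sec:cone}, theorem \ref{theo:compact} in section \ref{sec:compact}, and theorem \ref{theo:plateau} in section \ref{sec:plateau}, which also contains the two examples. The appendix gives the proofs of two lemmas on grids in which the symplectic form plays no essential role.

\tableofcontents

\section{Definition of isotropic minimizing currents}\label{sec:def}
We use the theory of currents as presented in \cite{Federer}, \cite{Simon}. The group of compactly supported integral $j$-currents is $\I_j$, and $\cL_j\subset\I_j$ is the subgroup of isotropic ones. For $j\le1$ the two agree. A rectifiable current is isotropic if and only if $\omega$ vanishes on almost all of its tangent planes. Isotropy is preserved by restrictions and weak limits, by $\partial$ since $d\omega=0$, and in $\R^{2n}$ by translations and dilations.

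\begin{definition}\label{def:min}
Let $U$ be open in a symplectic manifold with a Riemannian metric. An isotropic, locally integral $k$-current $T$ in $U$ with $\partial T=0$ is an \emph{isotropic minimizing cycle} if
\[
\M(T\res W)\le\M(T\res W+X)
\]
for every open $W\subset\subset U$ and every $X\in\cL_k$ that is supported in $W$ and bounds an integral current in $U$.
\end{definition}

Except in section \ref{sec:compact} we work in $\R^N$, $N=2n$. Balls are closed. The letter $C$ denotes constants that depend only on $n$, and further dependence is indicated.

We call an integral $0$-current $S$ admissible if $S(1)=0$. With this convention \emph{the boundary of every element of $\cL_{j+1}$, $j\ge0$, is admissible}. For $k=0$ theorem \ref{theo:cone} holds with the ordinary cone.

For a $1$-cycle $S$ the number $S(\lambda)$ is the integral of $\omega$ over any filling. So it is invariant under translations, and the ordinary isoperimetric and cone inequalities give
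\begin{equation}\label{eq:area}
\abs{S(\lambda)}\le C\,\M(S)\min\{\M(S),\diam\spt S\}.
\end{equation}
Conversely, every $t\in\R$ is the integral of $\lambda$ over an oriented circle of length $2\sqrt{\pi\abs t}$.

\section{Decompositions and their flux}\label{sec:flux}
Let $\cC_j$ be the free abelian group on the oriented $j$-cells of the cubical grid with vertex set $\Z^N$. We write $\delta$ for its boundary operator and reserve $\partial$ for the coefficients. For an abelian group $G$, the elements of $\cC_j(G)=\cC_j\otimes G$ are finite sums $A=\sum_\sigma\sigma\otimes A_\sigma$. Homomorphisms of $G$, such as $\partial$ or evaluation on $\lambda$, act on the coefficients and commute with $\delta$. For $j=0$ let $\Sigma A\in G$ be the sum of the coefficients. Note that $\Sigma\delta=0$.

If the coefficients are currents, we put $\norm A=\sum_\sigma\M(A_\sigma)$. We call $A$ \emph{local} if each $A_\sigma$ is supported within distance $C$ of $\sigma$. For coefficients in $\T=\R/\Z$ we put
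\[
\norm a=\sum_\sigma\dist(a_\sigma,\Z)^{1/2}.
\]
Both norms are subadditive and satisfy $\norm{\delta A}\le C\norm A$.

The next lemma is iterated slicing. Its proof is in appendix \ref{app:cut}.

\begin{lemma}\label{lem:cut}
Let $T\in\I_k$. After translating $T$ by almost any $z\in[0,1]^N$ there are local chains $T^j\in\cC_j(\I_{k-j})$, $0\le j\le k$, additive in $T$, with the following properties:
\begin{itemize}
\item[(i)] $\Sigma T^0=T$, and $\partial T^j=\delta T^{j+1}+(-1)^j(\partial T)^j$ for $j<k$;
\item[(ii)] the coefficients are supported in $\spt T$, and they are isotropic if $T$ is;
\item[(iii)] $\int_{[0,1]^N}\norm{T^j}\,dz\le C\,\M(T)$;
\item[(iv)] if $T$ is an element of $\cC_k$ regarded as a current, one may take $z=0$. Then the coefficients are cubical chains of the grid $\frac12\Z^N$, $\norm{T^j}\le C\,\M(T)$, and $T^k(1)=\kappa_kT$ with a sign $\kappa_k$ that depends only on $k$.
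\end{itemize}
\end{lemma}

\begin{definition}
Let $S\in\cL_k$, $k\ge1$, be an admissible cycle. A \emph{decomposition} of $S$ is a family $\bS=(S^0,\dotsc,S^k)$ of local chains $S^j\in\cC_j(\cL_{k-j})$ with
\begin{equation}\label{eq:dec}
\Sigma S^0=S,\qquad\partial S^j=\delta S^{j+1}\quad(0\le j<k).
\end{equation}
We put $\norm\bS=\sum_j\norm{S^j}$.
\end{definition}

By lemma \ref{lem:cut} a translate of $S$ has a decomposition with $\norm\bS\le C\,\M(S)$. We will also use decompositions that do not come from slicing.

Fix a vertex $v_\sigma$ of each cell $\sigma$. Let $Z_*\in\cC_k(\cL_1)$ be the chain whose coefficient at $\sigma$ is the cone over the $0$-current $S^k_\sigma$ with vertex $v_\sigma$. Thus
\[
\partial(Z_*)_\sigma=S^k_\sigma-S^k_\sigma(1)\cur{v_\sigma},\qquad\norm{Z_*}\le C\norm{S^k}.
\]

\begin{definition}
The \emph{flux} of $\bS$ is
\[
a(\bS)=(S^{k-1}-\delta Z_*)(\lambda)\ \bmod 1\quad\in\cC_{k-1}(\T).
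\]
\end{definition}

The flux is additive in $\bS$.

\begin{lemma}\label{lem:flux}
The flux $a=a(\bS)$ satisfies $\delta a=0$ if $k\ge2$ and $\Sigma a=0$ if $k=1$. Moreover $\norm a\le C\norm\bS$.
\end{lemma}
\begin{proof}
For $k\ge2$ we have $\delta a=(\partial S^{k-2})(\lambda)=S^{k-2}(\omega)=0$. For $k=1$ we have $\Sigma a=S(\lambda)=0$.

Let $\sigma$ be a $(k-1)$-cell. If $S^k$ vanishes on all $k$-cells that contain $\sigma$, then $S^{k-1}_\sigma$ is a cycle and $a_\sigma=S^{k-1}_\sigma(\lambda)\bmod1$. So \eqref{eq:area} gives $\dist(a_\sigma,\Z)^{1/2}\le C\,\M(S_\sigma^{k-1})$. Otherwise one of these $k$-cells carries a nonzero integral $0$-current, whose mass is at least $1\ge\dist(a_\sigma,\Z)^{1/2}$. Summing over $\sigma$ gives the estimate.
\end{proof}

\section{A periodic complex and thin tubes}\label{sec:complex}
The Heisenberg group $\He^n$ is $\R^N\times\R$ with the product
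\[
(x,y,t)(x',y',t')=(x+x',\,y+y',\,t+t'+x\cdot y').
\]
The form $dt-\lambda$ is left invariant, and its kernel defines a left invariant Carnot--Carath\'eodory distance. We need one fact about this distance.

\begin{theorem}[Wenger--Young \cite{WY}]\label{theo:WY}
For $1\le j\le n$, every Lipschitz map from the boundary of a Euclidean $j$-simplex to $\He^n$ has a Lipschitz extension to the simplex.
\end{theorem}

This is the Lipschitz extension theorem of \cite{WY} for the jet space $J^1(\R^n)=\He^n$.

The subgroup $\Gamma=\Z^{N+1}$ is a cocompact lattice with centre $\{0\}\times\Z$. Let $X\cong\R^N\times S^1$ be the quotient of $\He^n$ by this centre. Triangulate the closed manifold $\Gamma\backslash\He^n$ and lift the triangulation to $X$ and to $\He^n$. Then $\Z^N$ acts freely on the simplices of $X$, with finitely many orbits. Let $\cK_j$ be the group of finite integer simplicial $j$-chains of $X$, and let $\abs c$ be the sum of the absolute values of the coefficients of $c\in\cK_j$.

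We construct a $\Gamma$-equivariant map from the $n$-skeleton of $\He^n$ to $\He^n$. Send one vertex of each orbit to the identity. Then extend over one simplex of each orbit by theorem \ref{theo:WY}, in order of increasing dimension. Write the resulting map as $(u,t)$, with $u$ taking values in $\R^N$. On each simplex it is Lipschitz in the Euclidean sense and satisfies
\begin{equation}\label{eq:hor}
dt=u^*\lambda\quad\text{a.e.}
\end{equation}
Differentiating in the sense of distributions gives $u^*\omega=0$ a.e. The map $u$ descends to the $n$-skeleton of $X$. So it defines a chain map
\[
\Phi=u_\#\colon\cK_j\to\cL_j\qquad(0\le j\le n)
\]
that commutes with $\Z^N$ and satisfies $\M(\Phi c)\le C\abs c$. For each $v\in\Z^N$ fix a vertex $\hat v$ of $X$ with $u(\hat v)=v$. We say that $c\in\cK_j$ \emph{lies in} a subset of $\R^N$ if $u$ maps all its simplices into that set. This defines locality in $\cC_i(\cK_j)$, where we use the norm $\norm P=\sum_\sigma\abs{P_\sigma}$.

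\begin{lemma}\label{lem:model}
\begin{itemize}
\item[(i)] $(\Phi c)(\lambda)\in\Z$ for all $c\in\cK_1$, and there is a cycle $f\in\cK_1$ with $(\Phi f)(\lambda)=1$.
\item[(ii)] Let $0\le j\le n-1$. Let $c\in\cK_j$ be a cycle that lies in $B_r(v)$, $v\in\Z^N$, and suppose that $\Phi c$ is admissible. Then $c=\partial c'$, where $c'$ lies in $B_{C(r)}(v)$ and $\abs{c'}\le C(r)\abs c$.
\end{itemize}
\end{lemma}
\begin{proof}
By \eqref{eq:hor} the integral of $u^*\lambda$ along an edge is the increment of $t$ along a lift. It is an integer because vertices are mapped to $\Gamma$. By equivariance, for a closed edge path this integer is the winding number around $S^1$. Hence $c\mapsto(\Phi c)(\lambda)$ induces an isomorphism $H_1(X)\to\Z$, and (i) follows.

Since $X$ is connected and $H_j(X)=0$ for $j\ge2$, every cycle $c$ as in (ii) is a boundary. We may assume $v=0$. Only finitely many simplices lie in $B_r(0)$. So the cycles in question form a subgroup of a finitely generated free abelian group. Choose a basis of this subgroup and a filling of each basis element, and extend additively.
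\end{proof}

\begin{lemma}\label{lem:tube}
Let $\varepsilon>0$. There are homomorphisms $\tau_\varepsilon$ from the cubical $j$-chains of the grid $\varepsilon\Z^N$, regarded as currents, to $\cL_{j+1}$, for $0\le j\le n-1$, such that
\begin{itemize}
\item[(i)] $\tau_\varepsilon\cur v$ is a cycle with $(\tau_\varepsilon\cur v)(\lambda)=\varepsilon^2$ for each vertex $v$;
\item[(ii)] $\partial\tau_\varepsilon A=\tau_\varepsilon\partial A$ if $A$ has positive dimension;
\item[(iii)] $\M(\tau_\varepsilon A)\le C\varepsilon\,\M(A)$, and $\tau_\varepsilon A$ is supported within distance $C\varepsilon$ of $\spt A$.
\end{itemize}
\end{lemma}
\begin{proof}
By dilation it suffices to treat $\varepsilon=1$. We define $\Z^N$-equivariant homomorphisms $\hat\tau\colon\cC_j\to\cK_{j+1}$ by induction on $j$. The origin is sent to $f$. For one $j$-cell $\sigma$ of each orbit, $j\ge1$, let $\hat\tau\sigma$ be a filling of the $j$-cycle $\hat\tau\delta\sigma$. It exists by lemma \ref{lem:model}; for $j=1$ note that the cycle is a difference of two translates of $f$. Put $\tau_1=\Phi\hat\tau$. Property (iii) holds because there are finitely many orbits.
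\end{proof}

\section{The cone inequality}\label{sec:cone}
We prove theorem \ref{theo:cone} by induction on $k$. Throughout this section $1\le k\le n-1$, and the theorem is assumed for cycles of dimension $0,\dotsc,k-1$.

The first lemma shows that, up to a boundary, a cycle can be broken into cycles of unit size. The cost is a filling of its flux.

\begin{lemma}\label{lem:break}
There is $C_1=C_1(n)\ge1$ with the following property. Let $\bS$ be a decomposition of an admissible $k$-cycle $S$, and let $a(\bS)=\delta b$ with $b\in\cC_k(\T)$. Suppose that all cells occurring in $\bS$ and $b$ are contained in $B_\rho(0)$. Then
\[
S=\partial R+\sum_{v\in\Z^N\cap B_\rho(0)}W_v,
\]
where $R\in\cL_{k+1}$ is supported in $B_{C(\rho)}(0)$, each $W_v$ is an admissible cycle supported in $B_{C_1}(v)$, and
\[
\sum_v\M(W_v)\le C_1(\norm\bS+\norm b),\qquad\M(R)\le C(\rho)(\norm\bS+\norm b).
\]
\end{lemma}
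\begin{proof}
By downward induction we construct $P^j\in\cC_j(\cK_{k-j})$ for $k\ge j\ge0$ and $Z^j\in\cC_j(\cL_{k-j+1})$ for $k\ge j\ge1$. All of them will be local, with norm at most $C(\norm\bS+\norm b)$. Put $Z^{k+1}=0$ and
\[
W^j=S^j-\Phi P^j-\delta Z^{j+1}.
\]
We require that the coefficients of $W^j$ are admissible cycles, and that
\begin{equation}\label{eq:zigzag}
\partial P^j=\delta P^{j+1}\quad(j<k),\qquad\partial Z^j=W^j\quad(j\ge1).
\end{equation}

\emph{Step 1: $j=k$.} Put $P^k_\sigma=S^k_\sigma(1)\,\hat v_\sigma$. Let $\gamma_\sigma$ be a circle through $v_\sigma$ with $\gamma_\sigma(\lambda)=b_\sigma\bmod1$ and length at most $C\dist(b_\sigma,\Z)^{1/2}$. Put $Z^k=Z_*+\sum_\sigma\sigma\otimes\gamma_\sigma$. Then $\partial Z^k=W^k$, and
\begin{equation}\label{eq:integer}
(S^{k-1}-\delta Z^k)(\lambda)=a(\bS)-\delta b=0\quad\bmod1.
\end{equation}

\emph{Step 2: from $j+1$ to $j$.} The coefficients of $\delta P^{j+1}$ are cycles, by \eqref{eq:zigzag} and $\delta\delta=0$. From \eqref{eq:dec} and \eqref{eq:zigzag} we get
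\begin{equation}\label{eq:bdry}
\Phi\delta P^{j+1}=\delta S^{j+1}-\delta W^{j+1}=\partial(S^j-\delta Z^{j+1}).
\end{equation}
So their images under $\Phi$ bound isotropic currents and are admissible. Lemma \ref{lem:model}(ii), applied to each coefficient, gives $P^j$ with $\partial P^j=\delta P^{j+1}$. By \eqref{eq:bdry} the coefficients of $W^j$ are isotropic $(k-j)$-cycles. If $k-j\ge2$ they are admissible.

If $j=k-1$, the numbers $q_\sigma=W^{k-1}_\sigma(\lambda)$ are integers by \eqref{eq:integer} and lemma \ref{lem:model}(i). By \eqref{eq:area} and locality, $\abs{q_\sigma}\le C\,\M(W^{k-1}_\sigma)$. We add to $P^{k-1}_\sigma$ the translate of $q_\sigma f$ by $v_\sigma$. This leaves $\partial P^{k-1}$ unchanged, preserves the bounds, and makes $W^{k-1}_\sigma$ admissible.

If $j\ge1$, the coefficients of $W^j$ have dimension less than $k$. The induction hypothesis then provides $Z^j$. There are at most $n$ steps, so all constants depend only on $n$.

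\emph{Step 3: summation.} Put $P=\Sigma P^0$ and $W_v=W^0_v$. Since $\Sigma\delta=0$, we have $\partial P=0$ and $S=\Phi P+\sum_vW_v$. In particular $\Phi P$ is admissible. The cycle $P$ lies in $B_{\rho+C}(0)$. Let $P'$ be its filling from lemma \ref{lem:model}(ii), and put $R=\Phi P'$.
\end{proof}

We measure a cycle by the product of its radius and its mass. In a ball of radius $L$ the flux has an obvious filling of norm $CL\,\M(S)$. With that filling, lemma \ref{lem:break} gains nothing. The next lemma reduces the cost to a small multiple of $L\,\M(S)$.

\begin{lemma}\label{lem:step}
There are $L\ge2C_1$ and $C_2$, depending only on $n$, such that every admissible $k$-cycle $S$ supported in $B_L(0)$ can be written as a finite sum
\[
S=\partial R+\sum_vW_v.
\]
Here $R\in\cL_{k+1}$ is supported in $B_{C_2}(0)$, each $W_v$ is an admissible cycle supported in a ball of radius $C_1$ with centre in $B_{C_2}(0)$, and
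\begin{equation}\label{eq:gain}
\M(R)\le C_2\,\M(S),\qquad C_1\sum_v\M(W_v)\le\tfrac12L\,\M(S).
\end{equation}
\end{lemma}
\begin{proof}
Let $L=K\ell$ with large integers $K$ and $\ell$, to be chosen in this order. Constants $C_K$ depend on $n$ and $K$, but not on $\ell$ or $S$. Let $M=\M(S)$, which we may assume positive, and put
\[
s=\ell^{1-k}M.
\]
After a translation by a vector in $[0,1]^N$, the cycle $S$ has a decomposition $\bS$ with $\norm\bS\le CM$. Its cells are contained in $[-2L,2L]^N$. Let $a=a(\bS)$.

\emph{Step 1: moving the flux to a coarse grid.} By lemmas \ref{lem:flux} and \ref{lem:coarse},
\[
a=a'+\delta b,\qquad\norm{a'}\le CM,\qquad\norm b\le C\ell M.
\]
Here $a'$ is a chain of a grid $w+\ell\Z^N$, $w\in\Z^N$, whose cells we call coarse. A coarse $j$-cell is identified with the sum of its $\ell^j$ unit cells. The chain $a'$ is a cycle, with $\Sigma a'=0$ if $k=1$. Its coefficients on coarse cells satisfy $\sum_\sigma\dist(a'_\sigma,\Z)^{1/2}\le Cs$.

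Moreover $a'$ is contained in a cube of the coarse grid with $8K$ cells along each side. Let $\nu=\nu(K,n,k)$ be the number of coarse $k$-cells of this cube. The augmented cellular chain complex of the cube has a contraction over $\Z$, which can be chosen depending only on $n$ and $K$. Applying it gives a coarse chain $b'$ with $\delta b'=a'$ and $\dist(b'_\sigma,\Z)^{1/2}\le C_Ks$. Lift $b'$ to a real coarse chain $\beta$ with coefficients in $[-\frac12,\frac12]$. Then
\begin{equation}\label{eq:beta}
a'=\delta\beta\bmod1,\qquad\abs{\beta_\sigma}\le C_K\min\{1,s^2\}.
\end{equation}

\emph{Step 2: rounding.} Put $\varepsilon=(2\lceil\nu/s\rceil)^{-1}$. The grid $\varepsilon\Z^N$ refines $\frac12\Z^N$, and
\begin{equation}\label{eq:eps}
\nu\varepsilon\le s,\qquad\varepsilon^{-2}\le C_K\max\{1,s^{-2}\}.
\end{equation}
Write $\beta=\varepsilon^2G+e$, where $G$ is an integer coarse chain and $0\le e_\sigma<\varepsilon^2$. By \eqref{eq:beta} and \eqref{eq:eps} we have $\abs{G_\sigma}\le C_K$, whatever the size of $s$. So with $A=\delta G$,
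\begin{equation}\label{eq:G}
\M(G)\le C_K\ell^k,\qquad\M(A)\le C_K\ell^{k-1}.
\end{equation}
Regarded as an element of $\cC_k(\T)$, the error satisfies
\begin{equation}\label{eq:e}
\norm e\le\nu\ell^k\varepsilon\le\ell^ks=\ell M.
\end{equation}

\emph{Step 3: subtracting a tube.} Apply lemma \ref{lem:cut}(iv) to the cubical $(k-1)$-cycle $A$, and put
\[
R_0=\kappa_{k-1}\tau_\varepsilon G,\qquad Y^j=\kappa_{k-1}\tau_\varepsilon A^j\quad(0\le j\le k-1),\qquad Y^k=0.
\]
By lemma \ref{lem:tube}, $\bY=(Y^0,\dotsc,Y^k)$ is a decomposition of $\partial R_0$. It is local with a dimensional constant because $\varepsilon\le1$. Its flux is
\[
a(\bY)=Y^{k-1}(\lambda)=\kappa_{k-1}\varepsilon^2A^{k-1}(1)=\varepsilon^2\delta G\quad\bmod1.
\]
Since $\varepsilon\ell^{k-1}\le M$, the bounds \eqref{eq:G} give
\[
\norm\bY\le C_KM,\qquad\M(R_0)\le C_K\ell M.
\]
Hence $\bS-\bY$ is a decomposition of $S-\partial R_0$, and by \eqref{eq:e}
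\[
\norm{\bS-\bY}\le C_KM,\qquad a(\bS-\bY)=\delta(b+e),\qquad\norm{b+e}\le C\ell M.
\]
The first bound is independent of $\ell$, and the constant in the last one is independent of $K$.

\emph{Step 4: choice of the constants.} Lemma \ref{lem:break} with $\rho=CL$ gives $S-\partial R_0=\partial R_1+\sum_vW_v$, where
\[
C_1\sum_v\M(W_v)\le C_1^2(C_K+C\ell)M=\Bigl(\frac{C_1^2C_K}{K\ell}+\frac{C_1^2C}{K}\Bigr)LM.
\]
Choose $K$ so that the second fraction is at most $\frac14$. Then choose $\ell\ge2C_1$ so that the first one is at most $\frac14$. Now $K$, $\ell$ and $\rho$ depend only on $n$, and $R=R_0+R_1$ has the required properties.
\end{proof}

\begin{proof}[Proof of theorem \ref{theo:cone}]
Let $\theta=C_1/L\le\frac12$. Apply lemma \ref{lem:step}, translated and dilated, first to $S$, then to each of the resulting cycles, and so on. After $i$ generations
\[
S=\partial(R_0+\dotsb+R_{i-1})+S_i.
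\]
Here $S_i$ is a finite sum of admissible cycles, each supported in a ball of radius $\theta^ir$. If $m_i$ is the sum of their masses, \eqref{eq:gain} gives
\[
\theta^ir\,m_i\le2^{-i}r\,\M(S),\qquad\M(R_i)\le C\theta^ir\,m_i\le C2^{-i}r\,\M(S).
\]
In generation $i$ the centres move by at most $C\theta^ir$. So all these currents are supported in $B_{Cr}(p)$.

The series $R=\sum_iR_i$ converges in mass. Hence $R$ is integer rectifiable and isotropic, and $\M(R)\le Cr\,\M(S)$. The cycle $S_i$ bounds a sum of ordinary cones of total mass at most $\theta^ir\,m_i$, so $S_i\to0$ weakly. Therefore $\partial R=S$, and $R$ is an integral current.
\end{proof}

\section{Compactness of isotropic minimizing currents}\label{sec:compact}
Let $(\cM,\omega)$ be a symplectic $2n$-manifold with a Riemannian metric, and let $2\le k\le n$.

\begin{lemma}[gluing]\label{lem:glue}
Let $V_i\in\cL_k$ be supported in a compact set $E\subset\cM$. Suppose that $\M(V_i)+\M(\partial V_i)\le\Lambda$ and that $V_i\to0$ weakly. Then along a subsequence there are $V_i'\in\cL_k$, supported within distance $o(1)$ of $E$, with
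\[
\partial V_i'=\partial V_i,\qquad\M(V_i')\to0.
\]
\end{lemma}
\begin{proof}
Embed $\cM$ isometrically in some $\R^D$, and cover a compact neighbourhood of $E$ by finitely many Darboux charts. In this proof $C$ may depend on these choices. For a $1$-cycle near $E$ of small diameter, define its \emph{area} as the integral of $\omega$ over a filling in a small geodesic ball. In a Darboux chart this is the integral of $\lambda$. We call such a $1$-cycle admissible if its area is zero. With this convention theorem \ref{theo:cone} holds in $\cM$ for all cycles near $E$ of sufficiently small diameter.

Fix a small $h>0$. We will find a subsequence and $V_i'$, supported within distance $Ch$ of $E$, with $\partial V_i'=\partial V_i$ and $\M(V_i')\le Ch\Lambda+o(1)$. A diagonal argument then finishes the proof. We use lemma \ref{lem:cut} in $\R^D$ for a grid of mesh $h$, translating the grid instead of the currents. Local now means within distance $Ch$. Only the finitely many cells near $E$ occur.

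\emph{Step 1: choice of the grid.} Under our bounds weak convergence implies flat convergence, \cite[Theorem 31.2]{Simon}. So along a subsequence $V_i=A_i+\partial B_i$, with integral currents in $\R^D$ such that $\sum_i(\M(A_i)+\M(B_i))<\infty$. By lemma \ref{lem:cut}(iii), $\norm{A_i^j}+\norm{B_i^j}\to0$ for almost every position of the grid. Put $U_i^j=(-1)^j(\partial V_i)^j$. By lemma \ref{lem:cut}(i), all coefficients of $V_i^j$ and $U_i^j$ then tend to zero in the integral flat norm. By Fatou's lemma we can choose the position and a further subsequence such that
\begin{equation}\label{eq:U}
\sum_{j=0}^{k-1}h^j\norm{U_i^j}\le C\Lambda.
\end{equation}
We now omit the index $i$. Recall that $\partial V^j=\delta V^{j+1}+U^j$.

\emph{Step 2: the one-dimensional pieces.} The coefficients of $V^k$ and $U^{k-1}$ are integral $0$-currents in $\cM$ whose flat norms tend to zero. For large $i$ each of them is a sum of differences $\cur p-\cur q$, with $\sum\abs{p-q}\to0$. Joining these pairs by geodesics gives local chains $H\in\cC_k(\cL_1)$ and $G^{k-1}\in\cC_{k-1}(\cL_1)$ with
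\[
\partial H=V^k,\qquad\partial G^{k-1}=U^{k-1},\qquad\norm H+\norm{G^{k-1}}\to0.
\]
The coefficients of $O=V^{k-1}-\delta H-G^{k-1}$ are $1$-cycles that tend weakly to zero. So their areas tend to zero. Add to each coefficient of $G^{k-1}$ a small circle of the corresponding area. Then the coefficients of $O$ are admissible, and still $\norm{G^{k-1}}\to0$.

\emph{Step 3: the higher pieces.} For $j=k-2,\dotsc,0$ we construct local chains $G^j\in\cC_j(\cL_{k-j})$ with
\begin{equation}\label{eq:Gj}
\partial G^j=\delta G^{j+1}+U^j,\qquad\norm{G^j}\le Ch\,(\norm{G^{j+1}}+\norm{U^j}).
\end{equation}
By theorem \ref{theo:cone} it suffices to check that the coefficients of
\[
\delta G^{j+1}+U^j=\partial V^j-\delta(V^{j+1}-G^{j+1})
\]
are admissible cycles. For $j=k-2$ this chain is $\partial V^{k-2}-\delta O$, and both terms have admissible coefficients. For $j<k-2$ the coefficients are isotropic and have dimension at least $2$. They are cycles because $\partial(V^{j+1}-G^{j+1})=\delta(V^{j+2}-G^{j+2})$.

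Put $V'=\Sigma G^0$. Then $\partial V'=\Sigma U^0=\partial V$. By \eqref{eq:U} and \eqref{eq:Gj}, $\M(V')\le Ch\Lambda+o(1)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{theo:compact}]
By the Federer--Fleming compactness theorem, along a subsequence $T_i$ converges to an isotropic, locally integral cycle $T$. We may also assume $\norm{T_i}\to\mu$, where $\mu\ge\norm T$ is a Radon measure.

Let $X\in\cL_k$ bound an integral current in $U$, and let $F\subset U$ be any compact set containing $\spt X$. By slicing and Fatou's lemma there is a small $t>0$ with the following properties. The set $W=\{\dist(\cdot,F)<t\}$ is relatively compact in $U$ and $\mu(\partial W)=0$. Along a further subsequence the currents
\[
V_i=(T_i-T)\res W
\]
are integral, with bounded boundary mass. Since $\mu(\partial W)=0$, we have $V_i\to0$ weakly.

Let $V_i'$ be given by lemma \ref{lem:glue}. The cycles $V_i'-V_i$ have bounded mass, stay in a compact subset of $U$, and tend weakly to zero. Hence they bound in $U$ for large $i$, \cite[\S9]{FF}. So $X+V_i'-V_i$ is allowed in definition \ref{def:min}. Adding it to $T_i$ gives
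\[
T_i\res(U\setminus W)+T\res W+X+V_i',
\]
and minimality yields $\norm{T_i}(W)\le\M(T\res W+X)+\M(V_i')$. In the limit,
\[
\norm T(W)\le\mu(W)\le\M(T\res W+X).
\]
This shows that $T$ is minimizing. The choice $X=0$ gives $\mu=\norm T$ on $W$. As $F$ was arbitrary, $\mu=\norm T$ on $U$.
\end{proof}

\section{Properties of the Plateau problem}\label{sec:plateau}

\subsection{Existence and dependence on the boundary}

\begin{proof}[Proof of theorem \ref{theo:plateau}]
Suppose that $S=\partial T$, where $T$ is isotropic and has finite mass. Then $S$ is isotropic. If $k=1$, take a cutoff function $\chi$ that equals $1$ on $B_r(0)$, vanishes outside $B_{2r}(0)$ and satisfies $\abs{d\chi}\le C/r$. For large $r$,
\[
\abs{S(\lambda)}=\abs{T(d\chi\wedge\lambda)}\le C\norm T(\R^N\setminus B_r(0)),
\]
and the right side tends to zero. So $S$ is admissible.

Conversely, if $S$ is admissible, theorem \ref{theo:cone} provides a competitor. By the Federer--Fleming compactness theorem, \cite[Theorem 27.3]{Simon}, a minimizing sequence has a subsequence that converges weakly to an integer rectifiable current $T$. It is isotropic and has boundary $S$. By lower semicontinuity it has least mass.

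Finally let $Y_r=\partial(T\res B_r(0))-S$. For almost every large $r$ this is an admissible integral cycle, and $\int^\infty\M(Y_r)\,dr\le\M(T)$. So $r\,\M(Y_r)\to0$ along a sequence $r\to\infty$. Subtracting from $T\res B_r(0)$ the filling of $Y_r$ given by theorem \ref{theo:cone}, we obtain compactly supported competitors whose masses tend to $\M(T)$.
\end{proof}

Let $m(S)$ denote the least mass in theorem \ref{theo:plateau}.

\begin{corollary}
Let $S_i$ be admissible $k$-cycles, $1\le k\le n-1$, with bounded mass and supported in a fixed ball. If $S_i\to S$ weakly, then $m(S_i-S)\to0$. Hence $m(S_i)\to m(S)$, and every weak limit of minimizers for $S_i$ is a minimizer for $S$.
\end{corollary}
\begin{proof}
It suffices to prove the first claim along a subsequence. Theorem \ref{theo:cone} gives $S_i-S=\partial R_i$ with uniformly bounded masses and supports. We may assume that $R_i$ converges weakly to some $R\in\cL_{k+1}$, and then $\partial R=0$. Apply lemma \ref{lem:glue} to $V_i=R_i-R$. The other claims follow from $\abs{m(S_i)-m(S)}\le m(S_i-S)$ and lower semicontinuity.
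\end{proof}

\subsection{Two examples}
The first example is the thin cylinder of \cite{Minicozzi} in higher dimensions. It shows that theorem \ref{theo:cone} is sharp.

\begin{example}\label{ex:tube}
Let $1\le k\le n-1$ and $0<\varepsilon<1$. Let $S$ be the product of the circle of radius $\varepsilon$ in the $(x_1,y_1)$-plane with the boundary of the unit ball $B^k$ in the $(x_2,\dotsc,x_{k+1})$-plane. It is admissible, is supported in $B_2(0)$, and has mass comparable to $\varepsilon$. We claim that $m(S)\ge\varepsilon/C$.

Let $R\in\cL_{k+1}$ satisfy $\partial R=S$, and let $p=(x_2,\dotsc,x_{k+1})$. For every smooth $(k-1)$-form $\psi$ on $\R^k$, isotropy gives
\[
\pi\varepsilon^2\int_{B^k}d\psi=S(\lambda\wedge p^*\psi)=-R(\lambda\wedge p^*d\psi).
\]
Every $k$-form on $\R^k$ is exact. So for almost every $z\in B^k$ the slice $\langle R,p,z\rangle$ is a $1$-cycle on which $\lambda$ has integral $\pm\pi\varepsilon^2$. By \eqref{eq:area} its mass is at least $\varepsilon/C$. Integrating in $z$ proves the claim.
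\end{example}

The second example explains why the construction has to be infinite. The obstruction is a characteristic number of the periods, of the kind familiar from Dehn's theorem on tiling rectangles by squares.

\begin{example}\label{ex:torus}
Let $2\le k\le n-1$. Let $S$ be the product of circles in the planes $(x_i,y_i)$, $1\le i\le k$, whose enclosed areas $\alpha_1,\dotsc,\alpha_k$ are linearly independent over $\Q$. Then no fundamental singular cycle of the torus $S$ is the boundary of a finite singular chain of Lipschitz simplices $g$ with $g^*\omega=0$ a.e.

Suppose there were such a chain. Integration of $\lambda$ along edges defines a real $1$-cochain $\eta$ on the complex formed by its simplices and their faces. By the theorems of Fubini and Stokes, $g^*\lambda$ has integral zero around almost every triangle in a simplex, and by continuity around every one. So $\eta$ is a cocycle. Choose $\Q$-linear maps $\xi_i\colon\R\to\Q$ with $\xi_i(\alpha_i)=1$ and $\xi_i(\alpha_j)=0$ for $j\ne i$. On the torus the cocycles $\xi_i\circ\eta$ represent the standard basis of $H^1(S;\Q)$. Their cup product therefore takes the value $\pm1$ on the fundamental cycle. But a cocycle vanishes on boundaries.
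\end{example}

\begin{appendix}
\section{Cutting a current along a grid}\label{app:cut}
\begin{proof}[Proof of lemma \ref{lem:cut}]
Denote the coordinates by $\zeta_1,\dotsc,\zeta_N$. For fixed $i$ put
\[
T_{<t}=T\res\{\zeta_i<t\},\qquad s_tT=\partial(T_{<t})-(\partial T)_{<t},
\]
with $s_tT=0$ for $0$-currents. By the slicing theory, \cite[\S28]{Simon}, these are integral currents for almost every $t$. They satisfy $\partial s_tT=-s_t\partial T$ and $\int\M(s_tT)\,dt\le\M(T)$. They are supported in $\spt T$, and they are isotropic if $T$ is. The last statement also holds for currents in a symplectic submanifold of a Euclidean space, which is the case used in section \ref{sec:compact}.

Let $\mathcal E$ be the cellular chain complex of $\R$ with vertices $[m]$ and edges $[m,m+1]$, $m\in\Z$. Define
\[
\Delta_iT=\sum_m[m]\otimes\bigl(T_{<m+\frac12}-T_{<m-\frac12}\bigr)+\sum_m[m,m+1]\otimes s_{m+\frac12}T.
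\]
Give the tensor product the differential $d(\sigma\otimes T)=\delta\sigma\otimes T+(-1)^{\dim\sigma}\sigma\otimes\partial T$. In $d\Delta_iT$ the terms $[m]\otimes s_{m\pm1/2}T$ cancel, and what remains is $\Delta_i\partial T$.

Apply $\Delta_1,\dotsc,\Delta_N$ in this order, each time to the last factor. Since $\mathcal E^{\otimes N}=\cC_*$, the result is a sum $\Delta T=\sum_j\tilde T^j$ with $\tilde T^j\in\cC_j(\I_{k-j})$. It is defined after almost every translation, and $d\Delta T=\Delta\partial T$. Put $\kappa_j=(-1)^{j(j+1)/2}$ and $T^j=\kappa_j\tilde T^j$. Then the component of $d\Delta T=\Delta\partial T$ on $j$-cells is the relation in (i), and $\Sigma T^0=T$ by telescoping.

The coefficient at $\sigma$ is supported in the cell dual to $\sigma$, which gives locality. Property (ii) holds at each cut. Property (iii) follows by integrating the slicing inequality in one coordinate at a time.

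For (iv), a unit cell is a product of vertices and edges. Each cut replaces one edge by its two halves and its midpoint. In particular $\tilde\sigma^k=\sigma\otimes\cur{\text{centre of }\sigma}$ for a $k$-cell $\sigma$.
\end{proof}

\section{Cubical cycles with coefficients in $\R/\Z$}
The following is a discrete case of the deformation theorem for chains with coefficients in a normed group, compare \cite{White}.

\begin{lemma}\label{lem:coarse}
Let $\ell\in\N$, and let $a\in\cC_j(\T)$ with $\delta a=0$ (no condition if $j=0$). Then there are $w\in\Z^N$, a chain $a'$ of the grid $w+\ell\Z^N$ and $b\in\cC_{j+1}(\T)$ such that
\[
a=a'+\delta b,\qquad\norm{a'}\le\norm a,\qquad\norm b\le N\ell\norm a.
\]
Here $a'$ is subdivided into unit cells. The cells of $a'$ and $b$ lie within distance $\ell$ of those of $a$ in the maximum norm.
\end{lemma}
\begin{proof}
Fix $w_i\in\{0,\dotsc,\ell-1\}$. For $m\in\Z$ let $\underline m$ be the largest element of $w_i+\ell\Z$ that does not exceed $m$. On the complex $\mathcal E$ define
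\begin{align*}
p[m]&=[\underline m], & p[m,m+1]&=[\underline m,\underline{m+1}],\\
H[m]&=[\underline m,m], & H[m,m+1]&=0,
\end{align*}
where an interval stands for the sum of its unit edges. Then $p$ is a chain map and $\mathrm{id}-p=\delta H+H\delta$. Let $p_i$ and $H_i$ be these operators acting on the $i$-th factor of $\cC_*=\mathcal E^{\otimes N}$, with the usual sign for $H_i$. For a cycle $a$ we get
\[
a=p_ia+\delta H_ia,\qquad\norm{H_ia}\le\ell\norm a.
\]
The map $p$ sends a vertex to a vertex. It sends a given edge to a sum of $\ell$ edges for one value of $w_i$, and to zero for all others. So the average of $\norm{p_ia}$ over $w_i$ is at most $\norm a$, and we choose $w_i$ with $\norm{p_ia}\le\norm a$. Doing this successively for $i=1,\dotsc,N$ gives $a'=p_N\dotsm p_1a$ and $b$.
\end{proof}
\end{appendix}

\end{document}
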